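\documentclass[11pt, a4paper, oneside]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks, citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\DeclareMathOperator{\dv}{div}

\title[BV regularity for degenerate convection-diffusion equations]{Anisotropic degenerate convection-diffusion equations: a characterization of the BV regularizing effect}
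\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider entropy solutions of $\p_t u+\dv f(u)=\dv(b(u)\nabla u)$ with bounded measurable initial data in any space dimension. The diffusion matrix may be singular for every value of $u$. We show that all solutions become locally $BV$ in space and time if and only if $b(v)\xi\cdot\xi$, $b''(v)\xi\cdot\xi$ and $f''(v)\cdot\xi$ never vanish together for $\xi\neq0$. If the first two quantities never vanish together and $b$ has a regular square root, then $\nabla u$ lies in weak $L^{3/2}$, and this exponent is optimal. The proofs rest on a dissipation identity for convex functions of the space-time gradient.
\end{abstract}

\maketitle

\section{Introduction and main results}

We determine when the entropy solutions of the Cauchy problem
\begin{equation}\label{eq:cauchy}
\begin{cases}
\p_t u+\dv f(u)=\dv(b(u)\nabla u)&\text{in }(0,\infty)\times\R^d,\\
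u(0)=u_0&\text{on }\R^d,
\end{cases}
\end{equation}
gain a full derivative at positive times. The initial datum is only measurable and takes values in a compact interval $I$ with non-empty interior. Throughout, we assume that
\[
f\in C^2(\R;\R^d),\qquad b\in C^3(\R;\R^{d\times d}),\qquad b(v)=b(v)^T\geq0\quad\text{for all }v\in\R.
\]
The matrix $b(v)$ may have a kernel for every $v$, and the kernel may rotate with $v$.

Equations of this type describe two-phase flow in porous media and sedimentation, see e.g.\ \cite{BCBT99}. Vol'pert and Hudjaev \cite{VH69} constructed solutions of bounded variation for regular data. Uniqueness of entropy solutions is due to Carrillo \cite{Ca99} for scalar $b$ and to Chen and Perthame \cite{CP03} in the anisotropic case. The theory for non-integrable bounded data can be found in \cite{AEJ24}.

Two mechanisms that produce a full derivative from rough data are classical. One is uniform parabolicity. The other is Oleinik's one-sided estimate \cite{Ol57} for $d=1$, $b=0$ and $f''\neq0$. Related pointwise estimates are known for particular structures, see \cite{EVZ93,Ta96,Va07}, and for homogeneous nonlinearities the time derivative is controlled by scaling \cite{BC81}.

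For the general equation, regularity has been studied through kinetic formulations and velocity averaging, starting with Lions, Perthame and Tadmor \cite{LPT94}. Tadmor and Tao \cite{TT07} obtained fractional Sobolev estimates for anisotropic diffusion, and extensions were given in \cite{GH18,Ge21,EKM25}. If $f=0$ and the symbol $b(v)\xi\cdot\xi$ is non-degenerate of order $\alpha$, the method of \cite{TT07} yields $W^{s,1}_\loc$ for $s<2\alpha/(2\alpha+1)$. The mildest degeneracy of a smooth $b\geq0$ corresponds to $\alpha=1/2$, and hence to $s<1/2$. For the porous medium equation, $b(v)=|v|^{m-1}\Id$, the range $s<2/m$ is reached in \cite{Ge21,GST20}, also in the presence of a force. For Burgers' equation, arguments that only use the finiteness of the entropy dissipation cannot go beyond $s=1/3$ \cite{DW03}.

Our aim is to find all equations \eqref{eq:cauchy} that regularize from $L^\infty$ to $BV$. The answer is the following condition:
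\begin{equation}\label{eq:N}\tag{N}
b(v)\xi\cdot\xi+|b''(v)\xi\cdot\xi|+|f''(v)\cdot\xi|>0\qquad\text{for all }v\in I,\ \xi\in\R^d\setminus\{0\}.
\end{equation}
If $b=\sigma\sigma^T$ with $\sigma\in C^2$, then \eqref{eq:N} says that $f''(v)$ and the columns of $\sigma(v)$ and $\sigma'(v)$ span $\R^d$.

\begin{theorem}\label{thm:BV}
The following statements are equivalent.
\begin{enumerate}[(i)]
\item Condition \eqref{eq:N} holds.
\item For every $u_0\in L^\infty(\R^d;I)$, the entropy solution $u$ of \eqref{eq:cauchy} belongs to $BV_\loc((0,\infty)\times\R^d)$.
\item For every $u_0\in L^\infty(\R^d;I)$, there is $t\in(0,1]$ such that $u(t)\in BV_\loc(\R^d)$.
\end{enumerate}
In this case there is a constant $C$, depending only on $f$, $b$ and $I$, such that
\begin{equation}\label{eq:BV}
|\nabla u(t)|(B_1(x_0))+\frac{\|u(t')-u(t)\|_{L^1(B_1(x_0))}}{t'-t}\leq Ct^{-3}
\end{equation}
for all $x_0\in\R^d$ and $0<t<t'\leq1$.

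If \eqref{eq:N} fails and $f\in C^3$, $b\in C^4$, then there is $u_0\in L^\infty(\R^d;I)$ such that $u(t)\notin W^{s,1}_\loc(\R^d)$ for all $s>1/2$ and $t\in[0,1]$.
\end{theorem}

Thus an equation with smooth coefficients gains either one derivative or at most half a derivative. Condition \eqref{eq:N} allows shocks, so $BV$ cannot be replaced by $W^{1,1}$ in general. Our second result concerns the case where the diffusion alone is responsible for the regularization, that is,
\begin{equation}\label{eq:P}\tag{P}
b(v)\xi\cdot\xi+|b''(v)\xi\cdot\xi|>0\qquad\text{for all }v\in I,\ \xi\in\R^d\setminus\{0\}.
\end{equation}

\begin{theorem}\label{thm:Sobolev}
Assume \eqref{eq:P} and that $b=\sigma\sigma^T$ with $\sigma\in C^3(\R;\R^{d\times m})$. Then, for every $u_0\in L^\infty(\R^d;I)$, the entropy solution satisfies $\nabla u\in L^\gamma_\loc((0,\infty)\times\R^d)$ for $1\leq\gamma<3/2$. More precisely, there is $C=C(f,\sigma,I)$ such that
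\begin{equation}\label{eq:weak}
\big|\{(t,x)\in(t_0,1)\times B_1(x_0):|\nabla u(t,x)|>L\}\big|\leq Ct_0^{-3}L^{-3/2}
\end{equation}
for all $x_0\in\R^d$, $t_0\in(0,1)$ and $L>0$. In general, $\nabla u\notin L^{3/2}_\loc$.
\end{theorem}

\begin{example}\label{ex:main}
\leavevmode
\begin{enumerate}[(a)]
\item For $d=2$ and $b(v)=(1,v)\otimes(1,v)$, the diffusion has rank one for every $v$. Condition \eqref{eq:P} holds, and the order of differentiability rises from $s<1/2$ to $s=1$.
\item Condition \eqref{eq:P} holds for $b(v)=v^2\Id$. For bounded sign-changing solutions of $\p_tu=\frac13\Delta u^3$ in any dimension, the order rises from $s<2/3$ to $s=1$.
\item If $d=1$ and $f''\neq0$ on $I$, then \eqref{eq:N} holds for every $b$. The $BV$ smoothing of a uniformly convex flux therefore survives the addition of an arbitrary degenerate diffusion of class $C^3$.
\item For $d=3$, $f(v)=(0,0,v^2/2)$ and $b(v)=(1,v,v^2)\otimes(1,v,v^2)$, condition \eqref{eq:N} holds. Neither the convection nor the diffusion regularizes to $BV$ by itself.
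\end{enumerate}
\end{example}

To our knowledge, no $L^\infty$ to $BV$ estimate was available for diffusion matrices with a rotating kernel. We do not determine the optimal fractional exponent when \eqref{eq:N} fails, and we do not claim that the power $t^{-3}$ is sharp, see Remark~\ref{rmk:scaling}.

Our approach is an integral form of Bernstein's method. The classical $BV$ bound follows from the fact that $\int|\nabla u|$ does not increase in time. We keep the dissipation that is discarded in this argument. It controls the derivatives of the direction of $\nabla u$ along the diffusion, and an integration by parts converts this into a bound for $\int b''(u)\nabla u\cdot\nabla u/|\nabla u|$. To exploit the convection, we shift the gradient by a large multiple of $f''(u)$. Together, the two effects make the total variation decay at any prescribed exponential rate, up to an error that is polynomial in the rate.

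Section~\ref{sec:pre} fixes notation and collects the known results that we use. In Section~\ref{sec:id} we derive identities for smooth solutions. Theorem~\ref{thm:BV} is proved in Section~\ref{sec:BV} and Theorem~\ref{thm:Sobolev} in Section~\ref{sec:Sob}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

The operators $\nabla$ and $\dv$ act in $x$, and primes denote derivatives of functions of one variable. Inequalities between symmetric matrices are meant in the sense of quadratic forms. For a symmetric bilinear form $H$ we write $H[z]^2=H[z,z]$. The total variation of $\nabla u(t)$ on a ball $B$ is denoted by $|\nabla u(t)|(B)$. Integrals without a specified domain are taken over $\R^d$ with respect to $x$.

Given $x_0\in\R^d$, we use the weight
\[
w(x)=\exp\big(-\sqrt{1+|x-x_0|^2}\big),
\]
which satisfies $|\nabla w|+|\nabla^2w|\leq C_dw$. No constant below depends on $x_0$. After adding a constant to $u$, we may assume that $0\in I$.

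\subsection{Entropy solutions}

Write $b=\sigma\sigma^T$ with a continuous matrix $\sigma$ whose columns are $\sigma_\alpha$. For $\psi\in C(\R)$ let $\Sigma^\psi_\alpha$ be a primitive of $\psi\sigma_\alpha$. For $\eta\in C^2(\R)$ let $f^\eta$ and $B^\eta$ be primitives of $\eta'f'$ and $\eta'b$.

\begin{definition}\label{def:entropy}
A bounded function $u\in C([0,\infty);L^1_\loc(\R^d))$ with $u(0)=u_0$ is an \emph{entropy solution} of \eqref{eq:cauchy} if
\begin{enumerate}[(i)]
\item $g_\alpha:=\dv\Sigma^1_\alpha(u)\in L^2_\loc([0,\infty)\times\R^d)$ and $\dv\Sigma_\alpha^\psi(u)=\psi(u)g_\alpha$ for all $\alpha$ and all $\psi\in C(\R)$;
\item for every convex $\eta\in C^2(\R)$ we have, in the sense of distributions,
\[
\p_t\eta(u)+\dv f^\eta(u)-\sum_{i,j}\p_i\p_jB^\eta_{ij}(u)\leq-\eta''(u)\sum_\alpha g_\alpha^2.
\]
\end{enumerate}
\end{definition}

Part (a) of the next proposition can be found in \cite{AEJ24}, which builds on \cite{CP03}. Part (b) is a special case of the continuous dependence estimate of Chen and Karlsen \cite{CK06}.

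\begin{proposition}\label{prop:known}
\leavevmode
\begin{enumerate}[(a)]
\item For every $u_0\in L^\infty(\R^d;I)$ there is a unique entropy solution, and it takes values in $I$. Any two such solutions satisfy
\[
\int|u(t)-\tilde u(t)|\,w\leq \exp(Ct)\int|u_0-\tilde u_0|\,w,\qquad C=C(f,b,I).
\]
\item Let $u_0\in C_c^\infty(\R^d;I)$, and let $u$ and $\tilde u$ be the entropy solutions with this datum and with coefficients $(f,b)$ and $(\tilde f,\tilde b)$. Then
\[
\|u(t)-\tilde u(t)\|_{L^1(\R^d)}\leq C(u_0)\Big(t\|f'-\tilde f'\|_{L^\infty(I)}+\sqrt t\,\|b^{1/2}-\tilde b^{1/2}\|_{L^\infty(I)}\Big).
\]
\end{enumerate}
\end{proposition}

The entropy solution is obtained by vanishing viscosity, so it does not depend on the choice of $\sigma$.

\subsection{Smooth approximations}\label{sec:approx}

Suppose that $f$ and $b$ are smooth, $b$ is positive definite on $\R$ and $u_0\in C_c^\infty(\R^d;I)$. By \cite[Chapter V, Theorem 8.1]{LSU68}, the maximum principle and linear Schauder theory, \eqref{eq:cauchy} has a smooth solution with values in $I$, all of whose derivatives are bounded on $[0,1]\times\R^d$. It is the entropy solution. We call this the \emph{smooth setting}.

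For general coefficients we use
\begin{equation}\label{eq:moll}
f_k=f*\rho_k,\qquad b_k=b*\rho_k+k^{-1}\Id,
\end{equation}
where $\rho_k\geq0$ are standard mollifiers. Then $f_k\to f$ in $C^2_\loc$ and $b_k\to b$ in $C^3_\loc$. Every $u_0\in L^\infty(\R^d;I)$ is an almost everywhere limit of functions in $C_c^\infty(\R^d;I)$. By Proposition~\ref{prop:known} and a diagonal argument, every entropy solution with values in $I$ is therefore a limit in $C([0,1];L^1_\loc(\R^d))$ of solutions in the smooth setting, with coefficients from a subsequence of \eqref{eq:moll}. The same is true for any other smooth, positive definite approximation of $b$ that converges uniformly on $I$.

\section{Identities for non-degenerate problems}\label{sec:id}

In this section we work in the smooth setting. We write
\[
p=\nabla u,\qquad q=\p_tu,\qquad P=(q,p),\qquad\kappa=f''(u)\cdot p,
\]
and usually omit the argument $u$ of the coefficients. For a scalar or vector valued function $\phi$ we set $\Gamma(\phi)=\sum_kb\nabla\phi_k\cdot\nabla\phi_k$. Multiplying the equation by $uw$ gives, with $\eta(v)=v^2/2$,
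\[
\ddt\int\eta(u)w+\int\Gamma(u)w=\int\big(f^\eta(u)\cdot\nabla w+B^\eta(u):\nabla^2w\big).
\]
Hence
\begin{equation}\label{eq:energy}
\int_0^1\!\!\int\Gamma(u)\,w\leq C,
\end{equation}
where $C$ depends only on $d$, $I$ and $\sup_I(|f'|+|b|)$.

\subsection{Factorizations of the diffusion matrix}

\begin{definition}
Smooth functions $\sigma,\tau\colon I\to\R^{d\times m}$ form an \emph{admissible pair} if
\[
b=\sigma\sigma^T,\qquad b'=\sigma\tau^T+\tau\sigma^T.
\]
\end{definition}

If $b=\sigma\sigma^T$, then $(\sigma,\sigma')$ is admissible. Allowing other choices of $\tau$ lets us bound it in terms of $b''$. The next lemma adapts Glaeser's inequality \cite{Gl63} and the proof that $b^{1/2}$ is Lipschitz \cite{Fr68,PS68}.

\begin{lemma}\label{lem:pair}
Let $M=1+\sup_{I+[-1,1]}|b'''|$, let $\eps\in(0,1]$ and set
\[
Q_\eps=b''+M\eps\Id+2\eps^{-2}b.
\]
Then there is an admissible pair such that $|\tau^T\xi|^2\leq d^2\,Q_\eps\xi\cdot\xi$ on $I$ for all $\xi\in\R^d$.
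\end{lemma}

\begin{proof}
For $v\in I$ and $|h|\leq\eps$, Taylor's formula gives
\[
0\leq b(v+h)\leq b(v)+hb'(v)+\frac{h^2}{2}\big(b''(v)+(M-1)\eps\Id\big).
\]
Taking $h=\pm\eps$ we find $\pm b'\leq\frac\eps2(Q_\eps-\eps\Id)$. In particular $Q_\eps\geq\eps\Id$. Moreover,
\[
b+hb'+\frac{h^2}2Q_\eps\geq0\qquad\text{for all }h\in\R.
\]
Indeed, this follows from Taylor's formula if $|h|\leq\eps$, and from $\pm b'\leq\frac\eps2Q_\eps$ if $|h|\geq\eps$. Considering the discriminant, we obtain
\begin{equation}\label{eq:glaeser}
(b'\xi\cdot\xi)^2\leq2(b\xi\cdot\xi)(Q_\eps\xi\cdot\xi).
\end{equation}

Put $R=Q_\eps^{1/2}$, $S=(R^{-1}bR^{-1})^{1/2}$ and $A=R^{-1}b'R^{-1}$. Since $S$ is positive definite, the equation $ST+TS=A$ has a unique solution $T$, which is symmetric. All these matrices are smooth in $v$, and $\sigma=RS$, $\tau=RT$ form an admissible pair.

By \eqref{eq:glaeser} we have $|A\xi\cdot\xi|\leq\sqrt2\,|S\xi||\xi|$. Fix $v$ and choose an orthonormal basis in which $S=\operatorname{diag}(s_1,\dots,s_d)$. Polarization yields $|A_{ij}|\leq s_i+s_j$, so that $|T_{ij}|=|A_{ij}|/(s_i+s_j)\leq1$. Consequently $|\tau^T\xi|=|TR\xi|\leq d\,|R\xi|$.
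\end{proof}

Given an admissible pair with columns $\sigma_\alpha,\tau_\alpha$, we define
\[
X_\alpha=\sigma_\alpha\cdot\nabla,\qquad g_\alpha=\sigma_\alpha\cdot p,\qquad\theta_\alpha=\tau_\alpha\cdot p,\qquad Z_\alpha=X_\alpha P+\theta_\alpha P.
\]
The quantities $\sum_\alpha|X_\alpha\phi|^2=\Gamma(\phi)$, $|g|^2=\Gamma(u)$ and $\sum_\alpha|\sigma_\alpha|^2=\operatorname{tr}b$ do not depend on the pair.

\subsection{Evolution of functions of the gradient}

\begin{lemma}\label{lem:evolution}
Let $(\sigma,\tau)$ be admissible, let $\Phi=\Phi(v,P)$ be smooth on $I\times\R^{1+d}$ with Hessian $D^2\Phi$, and put $\Psi=P\cdot\Phi_P-\Phi$. With these functions evaluated at $(u,P)$, we have
\begin{multline}\label{eq:evolution}
\ddt\int\Phi w+\int\Big(\sum_\alpha D^2\Phi[(g_\alpha,Z_\alpha)]^2+\kappa\Psi\Big)w\\
\leq\int|\theta|^2\,\Phi_{PP}[P]^2\,w+C\int\big(|\Phi|+|\theta||\Psi|\big)w,
\end{multline}
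where $C$ depends only on $d$ and $\sup_I(|f'|+|b|)$.
\end{lemma}

\begin{proof}
Consider the linearized operator
\[
\mathcal L\rho=\p_t\rho+\dv(f'\rho)-\sum_{i,j}\p_i\p_j(b_{ij}\rho).
\]
It can be written as $\mathcal L\rho=\mathcal M\rho+V\rho$, where
\[
\mathcal M=\p_t+(f'-2b'p)\cdot\nabla-b:\nabla^2,\qquad V=\kappa-\dv(b'p).
\]
Differentiating the equation gives $\mathcal LP=0$, that is, $\mathcal MP=-VP$. The equation itself reads $\mathcal Mu=-b'p\cdot p=-2g\cdot\theta$. By the chain rule,
\begin{equation}\label{eq:chain}
\mathcal L\Phi=-2(g\cdot\theta)\Phi_v-V\Psi-\sum_\alpha D^2\Phi[(g_\alpha,X_\alpha P)]^2.
\end{equation}

If $A(v)$ is smooth and antisymmetric, then $\dv(A(u)\nabla u)=0$. Applying this to $A=\sigma\tau^T-\tau\sigma^T$ we get $\dv(b'p)=2\dv(\sigma\theta)$. Therefore
\[
-V\Psi=-\kappa\Psi+2\dv(\Psi\sigma\theta)-2\sum_\alpha\theta_\alpha X_\alpha\Psi.
\]
Furthermore,
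\[
X_\alpha\Psi=D^2\Phi[(0,P),(g_\alpha,X_\alpha P)]-g_\alpha\Phi_v.
\]
We insert both formulas in \eqref{eq:chain}. The terms containing $\Phi_v$ cancel, and completing the square gives
\[
\mathcal L\Phi+\sum_\alpha D^2\Phi[(g_\alpha,Z_\alpha)]^2+\kappa\Psi=|\theta|^2\Phi_{PP}[P]^2+2\dv(\Psi\sigma\theta).
\]
Now \eqref{eq:evolution} follows by multiplying with $w$ and integrating by parts.
\end{proof}

\subsection{Two divergence identities}

The following identities will be used to bound the dissipation in \eqref{eq:evolution} from below.

\begin{lemma}\label{lem:div}
Let $(\sigma,\tau)$ be admissible and let $r=r(t,x)$ be smooth and positive. Then
\begin{align}
\dv\Big(\sigma\tau^T\frac pr\Big)&=\frac{b''p\cdot p}{2r}+\sum_\alpha\tau_\alpha\cdot X_\alpha\Big(\frac pr\Big),\label{eq:div1}\\
\dv\Big(\frac qr\,bp\Big)&=\frac{q(q+f'\cdot p)}{r}+\sum_\alpha g_\alpha X_\alpha\Big(\frac qr\Big).\label{eq:div2}
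\end{align}
\end{lemma}

\begin{proof}
Both follow from the product rule. For \eqref{eq:div1}, note that the symmetric part of $\sigma\tau^T$ is $b'/2$, so that $(\sigma\tau^T)'p\cdot p=b''p\cdot p/2$. For \eqref{eq:div2}, use $\dv(bp)=q+f'\cdot p$.
\end{proof}

\section{BV regularity}\label{sec:BV}

We first prove an a priori estimate in the smooth setting and then construct irregular solutions when \eqref{eq:N} fails. Theorem~\ref{thm:BV} is deduced in Section~\ref{sec:proofBV}.

\subsection{The a priori estimate}

\begin{proposition}\label{prop:apriori}
In the smooth setting, assume that there are $K,c_0>0$ and $e\in C^\infty(\R;\R^d)$ such that
\begin{equation}\label{eq:coercive}
b''\xi\cdot\xi+K\,b\xi\cdot\xi+(f''\cdot\xi)(e\cdot\xi)\geq c_0|\xi|^2\qquad\text{on }I,\text{ for all }\xi\in\R^d.
\end{equation}
Then
\[
\int\big(|\p_tu(t)|+|\nabla u(t)|\big)w\leq Ct^{-3},\qquad 0<t\leq1.
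\]
The constant depends only on $d$, $I$, $K$, $c_0$ and upper bounds for $\|e\|_{C^2(I)}$, $\|f\|_{C^2(I)}$ and $\|b\|_{C^3(I+[-1,1])}$.
\end{proposition}

\begin{proof}
All constants have the stated dependence. In particular, they do not depend on $u_0$, on a lower bound for $b$, or on the parameters $\lambda\geq1$ and $\eps\in(0,1]$ used below.

We identify $P$ with $(0,q,p)\in\R\times\R\times\R^d$ and define
\[
E(v)=(1,0,-e(v)),\qquad\Phi(v,P)=|P+\lambda E(v)|.
\]
Along the solution we write
\[
Y=P+\lambda E(u),\qquad r=|Y|,\qquad n=\frac Yr,\qquad\nu=\frac Pr.
\]
The first component of $Y$ is $\lambda$. Hence $r\geq\lambda$ and
\begin{equation}\label{eq:r}
C^{-1}(\lambda+|P|)\leq r\leq C(\lambda+|P|).
\end{equation}

\emph{Step 1: The dissipation.} We apply Lemma~\ref{lem:evolution} with the pair that Lemma~\ref{lem:pair} provides for $\eps$. Let $\Pi=\Id-n\otimes n$. Since $\Pi Y=0$, we have $|\Pi P|=\lambda|\Pi E|\leq C\lambda$. Thus
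\[
\Phi_{PP}[P]^2=\frac{|\Pi P|^2}{r}\leq\frac{C\lambda^2}{r}.
\]
Next, $Z_\alpha+\lambda g_\alpha E'=X_\alpha Y+\theta_\alpha P$ and $\Pi X_\alpha Y=rX_\alpha n$. It follows that
\begin{align*}
D^2\Phi[(g_\alpha,Z_\alpha)]^2&=\frac1r\big|rX_\alpha n+\theta_\alpha\Pi P\big|^2+\lambda g_\alpha^2\,n\cdot E''\\
&\geq\frac r2|X_\alpha n|^2-\frac{C\lambda^2\theta_\alpha^2}{r}-C\lambda g_\alpha^2.
\end{align*}
We have $\nu=n-n_1E(u)$, where $n_1=\lambda/r$ is the first component of $n$. Therefore $|X_\alpha\nu|\leq C|X_\alpha n|+C\lambda|g_\alpha|/r$, and
\[
r\Gamma(\nu)\leq Cr\Gamma(n)+C\lambda\Gamma(u).
\]
Finally,
\[
\Psi=n\cdot P-r=-\lambda\,n\cdot E=\lambda\frac{e\cdot p}{r}-\lambda^2\frac{|E|^2}{r}.
\]
In particular $|\Psi|\leq C\lambda$. Using $|\kappa|\leq Cr$ and Young's inequality, we get
\[
\kappa\Psi\geq\lambda\frac{\kappa\,(e\cdot p)}{r}-C\lambda^2,\qquad|\theta||\Psi|\leq C\Big(\frac{\lambda^2|\theta|^2}{r}+r\Big).
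\]
We insert these bounds and $|\theta|^2\leq d^2Q_\eps p\cdot p$ in \eqref{eq:evolution}. This gives constants $c_1,C_1>0$ with
\begin{multline}\label{eq:step1}
\ddt\int rw+\int\Big(c_1r\Gamma(\nu)+\lambda\frac{\kappa\,(e\cdot p)}{r}\Big)w\\
\leq C_1\int\Big(\lambda^2\frac{Q_\eps p\cdot p}{r}+\lambda\Gamma(u)+r+\lambda^2\Big)w.
\end{multline}
This inequality no longer involves an admissible pair.

\emph{Step 2: The spatial gradient.} We now use the pair from Lemma~\ref{lem:pair} for the parameter $1$, for which $\sigma$ and $\tau$ are bounded. Integrating \eqref{eq:div1} against $w$ and using $|\nu|\leq C$, we obtain
\begin{equation}\label{eq:b2}
\int\frac{b''p\cdot p}{r}\,w\leq C\int\big(\Gamma(\nu)^{1/2}+1\big)w.
\end{equation}
By \eqref{eq:coercive},
\[
\kappa\,(e\cdot p)\geq c_0|p|^2-b''p\cdot p-K\Gamma(u).
\]
We use this in \eqref{eq:step1} and choose $\eps=\delta/\lambda$ with $\delta=\min\{1,c_0/(2C_1M)\}$. The contribution of $M\eps\Id$ to the right-hand side is then at most $\frac{c_0}{2}\lambda\int|p|^2w/r$. The contribution of $2\eps^{-2}b$ is at most $C\lambda^3\int\Gamma(u)w$, because $r\geq\lambda$. Hence
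\begin{multline*}
\ddt\int rw+\int\Big(c_1r\Gamma(\nu)+\frac{c_0}2\lambda\frac{|p|^2}{r}\Big)w\\
\leq(C_1\lambda^2+\lambda)\int\frac{b''p\cdot p}{r}\,w+C\int\big(r+\lambda^3(1+\Gamma(u))\big)w.
\end{multline*}
For the first term on the right we use \eqref{eq:b2} and
\[
C\lambda^2\Gamma(\nu)^{1/2}\leq\frac{c_1}2r\Gamma(\nu)+\frac{C'\lambda^4}{r}\leq\frac{c_1}2r\Gamma(\nu)+C'\lambda^3.
\]
The result is
\begin{equation}\label{eq:step2}
\ddt\int rw+c\int\Big(r\Gamma(\nu)+\lambda\frac{|p|^2}{r}\Big)w\leq C\int\big(r+\lambda^3(1+\Gamma(u))\big)w.
\end{equation}

\emph{Step 3: The time derivative.} We integrate \eqref{eq:div2} against $\lambda w$. Note that $q(q+f'\cdot p)\geq q^2/2-C|p|^2$ and $|bp|\leq C\Gamma(u)^{1/2}$, and that
\[
\lambda\Gamma(u)^{1/2}\Gamma(\nu)^{1/2}\leq r\Gamma(\nu)+\lambda\Gamma(u).
\]
Thus
\[
\lambda\int\frac{q^2}{r}\,w\leq C\int\Big(r\Gamma(\nu)+\lambda\frac{|p|^2}{r}+\lambda(1+\Gamma(u))\Big)w.
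\]
We add a small multiple of this inequality to \eqref{eq:step2}. By \eqref{eq:r} we have $r\leq C|P|^2/r+C\lambda$, and we conclude that
\[
\ddt\int rw+(c\lambda-C)\int rw\leq C\lambda^3\int(1+\Gamma(u))w.
\]

\emph{Step 4: Conclusion.} Let $N(t)=\int|P(t)|w$. The last inequality, \eqref{eq:energy} and \eqref{eq:r} provide $\lambda_0\geq1$ and $c_2,C_2>0$ such that
\[
N(t)\leq C_2\exp(-c_2\lambda t)\,N(t/2)+C_2\lambda^3,\qquad 0<t\leq1,\ \lambda\geq\lambda_0.
\]
Fix $\Lambda\geq\lambda_0$ with $C_2\exp(-c_2\Lambda)\leq1/16$ and take $\lambda=\Lambda/t$. Then
\[
t^3N(t)\leq\tfrac12(t/2)^3N(t/2)+C_2\Lambda^3.
\]
In the smooth setting $N$ is bounded on $[0,1]$. Taking the supremum over $t$, we obtain $t^3N(t)\leq2C_2\Lambda^3$.
\end{proof}

\subsection{Persistence of oscillations}

\begin{proposition}\label{prop:counter}
If \eqref{eq:N} fails, then there is $u_0\in L^\infty(\R^d;I)$ such that $u(t)\notin BV_\loc(\R^d)$ for all $t\in[0,1]$. If moreover $f\in C^3$ and $b\in C^4$, then also $u(t)\notin W^{s,1}_\loc(\R^d)$ for all $s>1/2$ and $t\in[0,1]$.
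\end{proposition}

We use oscillations of small amplitude and high frequency. For conservation laws this is the usual way of limiting the regularizing effect, see \cite{Ch83,DW03,Ju14}.

Let \eqref{eq:N} fail at $(v_0,\xi)$ with $|\xi|=1$. Replacing $u$ by $\pm(u-v_0)$, we may assume that $v_0=0$ and that $I$ contains an interval $[0,v_1]$ with $v_1>0$. Set
\[
a_0=f'(0)\cdot\xi,\qquad F(v)=(f(v)-f(0))\cdot\xi-a_0v,\qquad\beta(v)=b(v)\xi\cdot\xi,
\]
and let $B$ be the primitive of $\beta$ with $B(0)=0$. As $\beta\geq0$, we have
\begin{equation}\label{eq:flat}
F(0)=F'(0)=F''(0)=0,\qquad\beta(0)=\beta'(0)=\beta''(0)=0.
\end{equation}
If $U$ is an entropy solution of
\begin{equation}\label{eq:1d}
\p_tU+\p_yF(U)=\p_y^2B(U)\qquad\text{in }(0,\infty)\times\R,
\end{equation}
then $u(t,x)=U(t,x\cdot\xi-a_0t)$ is an entropy solution of \eqref{eq:cauchy}. This follows from Definition~\ref{def:entropy}, using the factorization $\beta=(\xi^T\sigma)(\xi^T\sigma)^T$. It therefore suffices to construct $U$.

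The following waiting time estimate keeps different wave packets apart. Its proof is a standard barrier argument, cf.\ \cite{Va07}.

\begin{lemma}\label{lem:barrier}
There is $\delta\in(0,v_1]$ with the following property. If $0\leq\psi\in C_c^2(\R)$, $\|\psi\|_{C^2}\leq\delta$ and $0\leq U_0\leq\psi$, then the entropy solution of \eqref{eq:1d} with datum $U_0$ satisfies $0\leq U(t)\leq2\psi$ for $t\in[0,1]$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:known}(a), we have $U\geq0$ and may assume that $U_0\in C_c^\infty(\R)$. By \eqref{eq:flat} there is $C_0>0$ such that $|F'|+\beta+|\beta'|\leq C_0v$ on $[0,1]$. Let $\delta=\min\{v_1,1/4,1/(8C_0)\}$ and $0<\eps\leq\delta$. For large $k$, the approximations \eqref{eq:moll} of $F$ and $\beta$ satisfy
\[
|F_k'|+\beta_k+|\beta_k'|\leq2C_0v\qquad\text{on }[\eps,1].
\]
For $t\in[0,1]$ the function $W=(1+t)(\psi+\eps)$ takes values in $[\eps,1]$. It satisfies $\p_tW\geq W/2$ and $|\p_yW|,|\p_y^2W|\leq2\delta$. Hence
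\[
\p_tW+F_k'(W)\p_yW-\beta_k(W)\p_y^2W-\beta_k'(W)(\p_yW)^2\geq\Big(\frac12-4C_0\delta\Big)W\geq0.
\]
The comparison principle for classical solutions gives $U_k\leq W$, where $U_k$ solves the approximate problem with datum $U_0$. We let $k\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:counter}]
By \eqref{eq:flat},
\[
\mu(h):=h+\frac1h\sup_{0\leq v\leq2h}\Big(|F'(v)|+\sqrt{\beta(v)}\Big)\to0\qquad\text{as }h\downarrow0.
\]
Choose $h_j>0$ with $\mu(h_j)\leq2^{-j^2}$, so that also $h_j\leq2^{-j^2}$. Put $\ell_j=\Lambda h_j\mu(h_j)$, where $\Lambda\geq1$ will be fixed below. Let $\zeta\in C_c^\infty((1,2))$ satisfy $0\leq\zeta\leq1$ and $\zeta\not\equiv0$. Then $\zeta_j(y)=\zeta(2^jy)$ is supported in $J_j=(2^{-j},2^{1-j})$. We define
\[
\psi=\sum_{j\geq j_0}h_j\zeta_j,\qquad U_0(y)=\sum_{j\geq j_0}h_j\zeta_j(y)\,\frac{1+\sin(y/\ell_j)}{2}.
\]
For large $j_0$, Lemma~\ref{lem:barrier} applies. Thus, for $t\in[0,1]$, the function $U(t)$ has compact support and $0\leq U(t)\leq2h_j$ on $J_j$. In particular,
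\[
|F(U)|\leq2h_j^2\mu(h_j),\qquad|B(U)|\leq2h_j^3\mu(h_j)^2\qquad\text{on }[0,1]\times J_j.
\]

Let $\phi_j(y)=\zeta_j(y)\sin(y/\ell_j)$. Since $2^j\ell_j\to0$, we have for all large $j$
\[
\int_\R U_0\phi_j\geq2c\,2^{-j}h_j,\qquad|\phi_j'|\leq C\ell_j^{-1},\qquad|\phi_j''|\leq C\ell_j^{-2},
\]
where $c,C>0$ depend only on $\zeta$. Testing \eqref{eq:1d} with $\phi_j$ gives
\[
\Big|\int_\R(U(t)-U_0)\phi_j\Big|\leq2C\,2^{-j}h_j\,(\Lambda^{-1}+\Lambda^{-2}),\qquad t\in[0,1].
\]
We fix $\Lambda$ so large that the right-hand side is at most $c\,2^{-j}h_j$. Then $\int_\R U(t)\phi_j\geq c\,2^{-j}h_j$ for all large $j$.

For large $j$, the function $\phi_j+\phi_j(\cdot-\pi\ell_j)$ is supported in $J_j$ and bounded by $C2^j\ell_j$. Since $|\phi_j|\leq1$, we obtain
\begin{align}
\|U(t)-U(t,\cdot+\pi\ell_j)\|_{L^1(\R)}&\geq\int_\R U(t)\big(\phi_j-\phi_j(\cdot-\pi\ell_j)\big)\nonumber\\
&\geq2c\,2^{-j}h_j-Ch_j\ell_j\geq c\,2^{-j}h_j.\label{eq:lower}
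\end{align}
If $U(t)$ were in $BV(\R)$, the left-hand side would be $O(\ell_j)=O(2^{-j^2}h_j)$, a contradiction.

Now let $f\in C^3$ and $b\in C^4$. Then $\beta\geq0$ and \eqref{eq:flat} force $\beta'''(0)=0$. Hence $\mu(h)=O(h)$ and $\ell_j=O(h_j^2)$. If $U(t)$ were in $W^{s,1}(\R)$ with $1/2<s<1$, the left-hand side of \eqref{eq:lower} would be $O(h_j^{2s})$. This is impossible because $h_j\leq2^{-j^2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:BV}}\label{sec:proofBV}

\begin{proof}[Proof of Theorem~\ref{thm:BV}]
Assume \eqref{eq:N}, and consider the compact set of all $(v,\xi)\in I\times\mathbb S^{d-1}$ with $b(v)\xi\cdot\xi=f''(v)\cdot\xi=0$. On this set $b''(v)\xi\cdot\xi\geq0$ because $b\geq0$, and the inequality is strict by \eqref{eq:N}. So $b''\xi\cdot\xi$ has a positive lower bound on an open neighbourhood of the set, while $b\xi\cdot\xi+(f''\cdot\xi)^2$ has one on the complement. Hence there are $K,c_0>0$ with
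\[
b''\xi\cdot\xi+K\,b\xi\cdot\xi+K(f''\cdot\xi)^2\geq3c_0|\xi|^2\qquad\text{on }I.
\]
Choose a smooth $e$ sufficiently close to $Kf''$ in $C(I)$. Then the approximations \eqref{eq:moll} satisfy \eqref{eq:coercive} for all large $k$, with the same $K$, $c_0$ and $e$.

By Proposition~\ref{prop:apriori}, the corresponding smooth solutions satisfy \eqref{eq:BV} with a constant that depends neither on $k$ nor on the initial datum. By Section~\ref{sec:approx} and the lower semicontinuity of the total variation, \eqref{eq:BV} holds for every entropy solution with values in $I$. It also applies to $u(s+\cdot)$ for every $s>0$, which proves (ii).

Statement (ii) implies that $u(t)\in BV_\loc(\R^d)$ for almost every $t$, and hence (iii). Proposition~\ref{prop:counter} shows that (iii) implies (i), and it contains the last assertion of the theorem.
\end{proof}

\begin{remark}\label{rmk:scaling}
Under \eqref{eq:P} one recovers the rates of the heat equation. In this case \eqref{eq:coercive} holds with $e=0$ for every flux. For $0<\rho\leq1$, the function $u(\rho^2t,x_0+\rho x)$ solves the equation with coefficients $(\rho f,b)$, so Proposition~\ref{prop:apriori} applies uniformly in $\rho$. Covering $B_1(x_0)$ by balls of radius $\rho=\sqrt t$, we find in the smooth setting
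\[
\int_{B_1(x_0)}\big(t^{1/2}|\nabla u(t)|+t\,|\p_tu(t)|\big)\leq C,\qquad0<t\leq1.
\]
Passing to the limit, the two terms in \eqref{eq:BV} are bounded by $Ct^{-1/2}$ and $Ct^{-1}$, respectively.
\end{remark}

\section{Sobolev regularity}\label{sec:Sob}

\subsection{An estimate for large gradients}

Theorem~\ref{thm:Sobolev} follows from the next proposition. We use the identities of Section~\ref{sec:id} again, but now the numerical constants matter, since they determine the exponent $3/2$.

\begin{proposition}\label{prop:tail}
Let the assumptions of Proposition~\ref{prop:apriori} hold. Suppose that $b=\sigma\sigma^T$ with a smooth $\sigma\colon\R\to\R^{d\times m}$ and that, for some $c_3>0$,
\begin{equation}\label{eq:span}
|\sigma^T\xi|^2+|(\sigma')^T\xi|^2\geq c_3|\xi|^2\qquad\text{on }I,\text{ for all }\xi\in\R^d.
\end{equation}
Then, for all $t_0\in(0,1)$ and $L\geq1$,
\begin{equation}\label{eq:tail}
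\int_{t_0}^1\!\int(|\nabla u|-L)_+\,w\leq Ct_0^{-3}L^{-1/2}.
\end{equation}
The constant depends only on $m$, $c_3$, a bound for $\|\sigma\|_{C^2(I)}$ and the quantities listed in Proposition~\ref{prop:apriori}.
\end{proposition}

\begin{proof}
We use the admissible pair $(\sigma,\sigma')$. In this proof we write
\[
r=(1+|p|^2)^{1/2},\qquad n=\frac pr,\qquad\Pi=\Id-n\otimes n,\qquad z_\alpha=X_\alpha p+\theta_\alpha p.
\]
Then $0\leq\Pi\leq\Id$ and $\Pi p=p/r^2$.

\emph{Step 1: The functional.} For $r\geq1$ let
\[
G(r)=\Big(\frac{Lr}{L+r}\Big)^{1/2}.
\]
A direct computation shows that
\begin{equation}\label{eq:G}
G\leq r^{1/2},\qquad0<G'\leq\tfrac12r^{-1/2},\qquad\frac Gr-2G'=\frac{G}{L+r}.
\end{equation}
Define $\varphi$ by $\varphi(1)=\varphi'(1)=1$ and $\varphi''=G'/(2r^2)$. Since $0<\varphi''\leq\frac14r^{-5/2}$, we have
\[
1\leq\varphi'\leq2,\qquad r\leq\varphi\leq2r,\qquad0\leq r\varphi'-\varphi\leq\tfrac12.
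\]
For $\Phi=\varphi(r)$ it follows that $|\Psi|=|r\varphi'-\varphi-\varphi'/r|\leq2$. The Hessian of $\Phi$ with respect to $p$ is $\varphi''\,n\otimes n+\varphi'\Pi/r$. Therefore
\[
\Phi_{PP}[P]^2\leq r^2\varphi''+\frac{\varphi'}{r}\leq\frac{G'}2+\frac2r,
\]
and the dissipation in \eqref{eq:evolution} is at least
\[
\mathcal D:=\sum_\alpha\Big(\frac{G'}{2r^2}(n\cdot z_\alpha)^2+\frac1r\,\Pi z_\alpha\cdot z_\alpha\Big).
\]
As $|\theta|+|\kappa|\leq Cr$, Lemma~\ref{lem:evolution} gives
\begin{equation}\label{eq:S1}
\ddt\int\varphi(r)w+\int\mathcal Dw\leq\int\Big(\frac{G'}{2}|\theta|^2+Cr\Big)w.
\end{equation}

\emph{Step 2: A lower bound for the dissipation.} We have
\[
X_\alpha r=n\cdot z_\alpha-\theta_\alpha\frac{|p|^2}{r},\qquad X_\alpha n=\frac1r\Pi z_\alpha-\theta_\alpha\frac{p}{r^3},
\]
and $\frac12b''p\cdot p=|\theta|^2+\sum_\alpha g_\alpha\,\sigma_\alpha''\cdot p$. By \eqref{eq:div1} and the product rule,
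\begin{align*}
\dv\big(G\,\sigma(\sigma')^Tn\big)={}&\Big(\frac Gr-G'\frac{|p|^2}{r^2}-\frac{G}{r^3}\Big)|\theta|^2+G\sum_\alpha g_\alpha\,\sigma_\alpha''\cdot n\\
&+\sum_\alpha\Big(\frac{G'}{r}\theta_\alpha\,(n\cdot z_\alpha)+\frac Gr\,\sigma_\alpha'\cdot\Pi z_\alpha\Big).
\end{align*}
Young's inequality and $G^2\leq r$ give
\[
\frac{G'}{r}|\theta_\alpha\,(n\cdot z_\alpha)|\leq\frac{G'}{2r^2}(n\cdot z_\alpha)^2+\frac{G'}2\theta_\alpha^2,\qquad
\frac Gr|\sigma_\alpha'\cdot\Pi z_\alpha|\leq\frac1r\,\Pi z_\alpha\cdot z_\alpha+C.
\]
Moreover, $G|g|\leq r+\Gamma(u)$ and $G|\theta|^2/r^3\leq C$. Hence
\[
\dv\big(G\,\sigma(\sigma')^Tn\big)\geq\Big(\frac Gr-\frac32G'\Big)|\theta|^2-\mathcal D-C(r+\Gamma(u)).
\]
Integrating against $w$, we obtain
\begin{equation}\label{eq:S2}
\int\Big(\frac Gr-\frac32G'\Big)|\theta|^2w\leq\int\big(\mathcal D+C(r+\Gamma(u))\big)w.
\end{equation}

\emph{Step 3: Conclusion.} Adding \eqref{eq:S1} and \eqref{eq:S2} and using \eqref{eq:G}, we find
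\[
\ddt\int\varphi(r)w+\int\frac{G}{L+r}|\theta|^2w\leq C\int(r+\Gamma(u))w.
\]
By \eqref{eq:span} we have $|\theta|^2\geq c_3(r^2-1)-\Gamma(u)$, and $G/(L+r)\leq1$. We integrate over $(t_0,1)$ and apply Proposition~\ref{prop:apriori} and \eqref{eq:energy}. This yields
\[
\int_{t_0}^1\!\int\frac{Gr^2}{L+r}\,w\leq Ct_0^{-3}.
\]
Where $r\geq L$ we have $G\geq(L/2)^{1/2}$ and $r^2/(L+r)\geq r/2$, and \eqref{eq:tail} follows.
\end{proof}

\subsection{Optimality of the exponent}

\begin{example}\label{ex:sharp}
We use a separable solution of the signed porous medium equation. Let $V\not\equiv0$ solve $V''=-\frac12(3V)^{1/3}$, with the real cube root. The quantity $\frac12(V')^2+\frac18|3V|^{4/3}$ is constant, so $V$ is periodic, of class $C^2$, and has simple zeros. We choose the amplitude so that $|3V|\leq1$ and set
\[
u(t,x)=(1+t)^{-1/2}\big(3V(x_d)\big)^{1/3}.
\]
Then $\p_tu=\p_{x_d}(u^2\p_{x_d}u)$. Thus $u$ solves \eqref{eq:cauchy} with $f=0$ and $I=[-1,1]$ for both diffusion matrices in Example~\ref{ex:main}(a) and (b).

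Near a zero $y_0$ of $V$, the gradient $|\nabla u|$ is comparable to $|x_d-y_0|^{-2/3}$. Hence $u\in W^{1,1}_\loc$ and $u\,\p_{x_d}u\in L^2_\loc$, while the flux $u^2\p_{x_d}u$ is of class $C^1$. The chain and product rules show that $u$ is an entropy solution, with equality in Definition~\ref{def:entropy}(ii). However, $\nabla u\notin L^{3/2}_\loc$.
\end{example}

\subsection{Proof of Theorem~\ref{thm:Sobolev}}

\begin{proof}[Proof of Theorem~\ref{thm:Sobolev}]
If $\sigma(v)^T\xi=0$, then $b''(v)\xi\cdot\xi=2|\sigma'(v)^T\xi|^2$. So \eqref{eq:P} and compactness imply \eqref{eq:span}. We approximate $f$ as in \eqref{eq:moll}, and $b$ by
\[
b_k=\sigma^{(k)}(\sigma^{(k)})^T,\qquad\sigma^{(k)}=\big(\sigma*\rho_k,\ k^{-1}\Id\big)\in\R^{d\times(m+d)}.
\]
Then $b_k$ is smooth and positive definite, and $b_k\to b$ in $C^3_\loc$. For large $k$, conditions \eqref{eq:coercive} and \eqref{eq:span} hold with uniform constants.

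By Section~\ref{sec:approx}, $u$ is the limit of smooth solutions $u_k$ that satisfy \eqref{eq:tail} uniformly. Their gradients are therefore equi-integrable on $(t_0,1)\times B_1(x_0)$. By the Dunford--Pettis theorem, $\nabla u$ is integrable on this set and is the weak $L^1$ limit of $\nabla u_k$. Since $p\mapsto(|p|-L)_+$ is convex,
\[
\int_{t_0}^1\!\int_{B_1(x_0)}(|\nabla u|-L)_+\leq Ct_0^{-3}L^{-1/2},\qquad L\geq1.
\]
Chebyshev's inequality now gives \eqref{eq:weak} for $L\geq2$, and for $L<2$ it is trivial. Applying \eqref{eq:weak} to the time translates of $u$, we obtain $\nabla u\in L^\gamma_\loc((0,\infty)\times\R^d)$ for all $\gamma<3/2$. The last assertion follows from Example~\ref{ex:sharp}.
\end{proof}

\end{document}
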